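\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand*{\p}{\partial}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\Sp}{\mathbb{S}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cK}{\mathcal{K}}
\newcommand*{\cW}{\mathcal{W}}
\newcommand*{\nn}{\mathbf{n}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\lap}{\triangle}
\newcommand*{\dvol}{d\mathrm{vol}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{Area-minimizing 3-currents with non-2D frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

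\begin{document}
\begin{abstract}
For every odd $m\ge3$ we construct an area-minimizing $3$-current in $\R^6$ whose only singularity is a branch point of density two, with a link of genus $m-1$. Its tangent function is the gradient of a Franceschini--Savin solution of the thin obstacle problem. For $m$ large, its frequency is not a half-integer.

We also construct an area-minimizing $3$-current in $\R^6$ with a branch point of frequency one. At scale $r$ its rescaled distance from the tangent plane is asymptotic to $(\log|\log r|/|\log r|)^{1/4}$.

Three is the lowest dimension in which any of this can happen. All the examples are special Lagrangian.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Branch points of area-minimizing currents}
Let $T$ be an $n$-dimensional area-minimizing integral current without boundary in an open subset of Euclidean space. A singular point of $T$ is called \emph{flat}, or a \emph{branch point}, if some tangent cone there is a plane $P$ with multiplicity $Q\ge2$. Suppose that the origin is such a point, and set
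\[
h(r):=\sup\{\dist(X,P): X\in\spt T\cap B_r\},\qquad \alpha:=\lim_{r\to0}\frac{\log h(r)}{\log r}.
\]
When the limit exists we call $\alpha$ the \emph{frequency} of $T$ at the origin.

For $n=2$, branch points are described by the work of Chang \cite{Ch} and Micallef--White \cite{MW}. Near the origin $T$ is a finite sum of branched disks, and
\begin{equation}\label{eq:2D}
\alpha\in\{\,j/q\ :\ j,q\in\Z,\ \ 1\le q\le Q,\ \ j>q\,\}.
\end{equation}
In particular $\alpha>1$, and $\alpha\in\frac12\Z$ if $Q=2$. By Weierstrass preparation, \eqref{eq:2D} holds also for complex varieties of any dimension.

For general $n$, Almgren \cite{A} proved that the singular set has dimension at most $n-2$. De Lellis--Minter--Skorobogatova \cite{DS,DMS} and Krummel--Wickramasekera \cite{KW1,KW3,KW4} showed that the tangent plane is approached at a power rate at $\mathcal H^{n-2}$-almost every branch point. The latter authors also extended much of the two-dimensional asymptotic description to almost every branch point.

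We show that the two-dimensional picture does not extend to all branch points. The disk structure, the quantization of $\alpha$ and the inequality $\alpha>1$ each fail for $n=3$.

\subsection{Main results}
We write points of $\CC^3$ as $x+iy$ and identify $\R^3$ with $\{y=0\}$. Let $\Omega$ be the standard holomorphic volume form. A current is \emph{special Lagrangian} if it is calibrated by $\re\Omega$, and it is then area-minimizing \cite{HL}.

For $m$ odd, let $u_m\colon\R^3\to\R$ be the homogeneous solution of the thin obstacle problem found by Franceschini--Savin \cite[Theorem 1]{FS}. Its homogeneity satisfies
\[
\bar\mu_m\in(m,m+1),\qquad m+1-\bar\mu_m\to0\quad\text{as}\quad m\to+\infty .
\]

\begin{theorem}\label{thm:main}
For each odd $m\ge3$ there is a special Lagrangian integral current $T$, without boundary in a neighborhood of $0\in\CC^3$, with the following properties.
\begin{itemize}
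\item[(a)] The origin is the only singular point of $T$, and the tangent cone there is $\R^3$ with multiplicity $2$.
\item[(b)] The support of $T$ is homeomorphic to the cone over a closed orientable surface of genus $m-1$.
\item[(c)] As $\lambda\to0$, the images of $\spt T$ under $(x,y)\mapsto(\lambda^{-1}x,\lambda^{1-\bar\mu_m}y)$ converge locally in Hausdorff distance to $\{y=\pm\nabla u_m(x)\}$.
\end{itemize}
In particular the frequency is $\bar\mu_m-1$, which is not in $\frac12\Z$ for $m$ large.
\end{theorem}

Our second example has the smallest possible frequency, $\alpha=1$.

\begin{theorem}\label{thm:one}
There is a special Lagrangian integral current $T$, without boundary in a neighborhood of $0\in\CC^3$ and smoothly immersed away from the origin, whose tangent cone at the origin is $\R^3$ with multiplicity $8$ and for which
\begin{equation}\label{eq:rate}
h(r)=(1+o(1))\ r\,\Big(\frac{\log|\log r|}{|\log r|}\Big)^{1/4}\qquad\text{as}\quad r\to0 .
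\end{equation}
\end{theorem}

\begin{remark}
Products with $\R^{n-3}$ give examples for every $n\ge3$, in every codimension at least three. The branch points of either kind then fill a set of dimension $n-3$.
\end{remark}

\subsection{Comments}
De Lellis--Skorobogatova attach to each flat singular point a \emph{singularity degree}. They prove that it is at least $1$, and that the excess decays like a power of $r$ if it is larger than $1$, see \cite[Section 1.2]{DS}. The origin in Theorem \ref{thm:one} therefore has singularity degree exactly $1$. Such points form an $\mathcal H^{n-2}$-null set by \cite{DMS}, and we have not found an example of one in the literature. Theorem \ref{thm:one} shows that they occur already for $n=3$, and that no dimension bound for them can be better than $n-3$.

The proof also shows that the tilt excess $\mathbf E(r)$ of this current is at least $c(h(r)/r)^2$. Hence even $\int_0\mathbf E(r)^2\,dr/r$ diverges, and uniqueness of flat tangent cones cannot be obtained by summing the excess over dyadic scales. In both of our examples the tangent plane is nevertheless unique.

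Logarithmic convergence is known for non-integrable cones with smooth link and multiplicity one, by Adams--Simon \cite{AS} and, in the special Lagrangian case, Chen--Lien \cite{CL}. A plane is integrable, and in Theorem \ref{thm:one} the slow rate comes from the interaction of different sheets through thin necks.

The works closest to Theorem \ref{thm:main} are the following. Franceschini--Mazzeo--Minter \cite{FMM} construct minimal submanifolds with stratified branch sets and new frequencies, as $C^{1,\alpha}$ two-valued graphs. Our examples are calibrated and their singularity is isolated. Answering a question of Donaldson \cite{D}, He \cite{He} uses $\Z/2\Z$ harmonic $1$-forms to construct smooth special Lagrangians close to a double cover of a compact one. We follow his strategy of solving the equation to high order while letting the branch locus move, and then correcting the remaining error. The construction of minimal submanifolds with prescribed asymptotics at a point goes back to Caffarelli--Hardt--Simon \cite{CHS}. Isolated singularities whose tangent cone is singular along a line were found by Joyce \cite{J}, Sz\'ekelyhidi \cite{Sz} and Ye \cite{Y}.

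We do not know whether the frequencies in Theorem \ref{thm:main} are irrational, nor the least density at which frequency one occurs for $n=3$.

\subsection{Connection with the thin obstacle problem}
The graph $y=\nabla u(x)$, suitably oriented, is special Lagrangian when
\begin{equation}\label{eq:SL}
\lap u=\det D^2u .
\end{equation}
If $u$ solves the thin obstacle problem, then $\pm u$ is a two-valued harmonic function, so it solves the linearization of \eqref{eq:SL}. At a regular free boundary point $u$ behaves like $\re z^{3/2}$, and the graph of $\pm\nabla u$ is \emph{smooth} there, like the curve $w^2=z$. This is why only the vertex of the cone $u_m$ survives as a singularity in Theorem \ref{thm:main}.

Theorem \ref{thm:one} comes from a problem with three thin obstacles. We describe the heuristic picture. The harmonic polynomial
\begin{equation}\label{eq:A}
A(x):=-(x_1x_2+x_2x_3+x_3x_1)
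\end{equation}
is nonnegative on the three planes $\{x_i+x_j=0\}$, and it vanishes there only along the coordinate axes. The nearby quadratic solution of \eqref{eq:SL} is $\eps A-\frac13\eps^3|x|^2+\dots$, which is slightly negative on the axes. If we require $u\ge0$ on the three planes, six narrow contact sectors open, and their reaction makes $\eps$ decrease slowly as $r\to0$. Odd reflection across the sectors closes up after eight sheets. Narrow contact sets produce slow convergence also at the anomalous points of the obstacle problem found by Figalli--Serra \cite{FiS}.

\subsection{Structure of the paper}
In Section \ref{sec:main} we introduce the notation, state a general criterion for correcting approximate solutions (Proposition \ref{prop:correct}), and prove Theorem \ref{thm:main}.

Theorem \ref{thm:one} is proved in Section \ref{sec:one}. There the link degenerates as $r\to0$, and the rate of decay is one of the unknowns.

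Section \ref{sec:correct} contains the proof of Proposition \ref{prop:correct}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\subsection{Notation and fronts}
Let $\Sp\subset\R^3$ be the unit sphere and set $r=|x|$, $s=\log r$. We write $dA$ for the area form of $\Sp$ and for its pull-backs. On a Riemann surface our sign convention is that $d*d\psi$ is the Laplacian of $\psi$ times the area form.

A \emph{front} on a surface $\Sigma$ is a smooth map
\[
\Lambda=(\omega,p,U)\colon\Sigma\to T\Sp\times\R,\qquad |\omega|=1,\quad p\cdot\omega=0,
\]
such that $dU=p\cdot d\omega$ and $(\omega,p)$ is an immersion. A point is \emph{graphical} if $\omega$ is a local diffeomorphism there. Near such a point $U$ is a function on $\Sp$ and $p$ is its gradient.

Consider a smooth family of fronts on closed surfaces $\Sigma_s$, $s<s_1$, which are the fibers of a $3$-manifold $M$. Given an \emph{amplitude} $\eps(s)>0$, we set $v:=\p_s\log\eps$ and define the \emph{lift} $\Phi=x+iy\colon M\to\CC^3$ by
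\begin{equation}\label{eq:lift}
x=r\omega,\qquad y=r\eps Y,\qquad Y:=p+\big((2+v)U+H\big)\omega,
\end{equation}
where $H:=\p_sU-p\cdot\p_s\omega$. The function $H$ does not depend on the local trivialization of $M$ used to define $\p_s$. We have $y\cdot dx=d(r^2\eps U)$, so $\Phi$ is Lagrangian wherever it is an immersion. Moreover,
\begin{equation}\label{eq:beta}
\beta:=x\cdot y-2r^2\eps U=r^2\eps(vU+H)\qquad\text{satisfies}\qquad d\beta=x\cdot dy-y\cdot dx .
\end{equation}

The \emph{error} is the $2$-form $\cE$ on the fibers defined by $\Phi^*\im\Omega=r^3\eps\,ds\wedge\cE$. In terms of $\xi:=d\omega+\omega\,ds$ and $\eta:=dY+(1+v)Y\,ds$,
\begin{equation}\label{eq:E}
ds\wedge\cE=\sum_{\text{cyclic}}\eta_1\wedge\xi_2\wedge\xi_3\ -\ \eps^2\,\eta_1\wedge\eta_2\wedge\eta_3 .
\end{equation}
At graphical points $\Phi$ is the gradient graph of $u=r^2\eps U$, and
\begin{equation}\label{eq:Egraph}
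\cE=\Big(\lap_\Sp U+(2+v+\p_s)(3+v+\p_s)U-\eps^{-1}\det D^2u\Big)\,dA,
\end{equation}
with $\p_s$ taken at a fixed point of $\Sp$. The last terms of \eqref{eq:E} and \eqref{eq:Egraph} correspond to each other.

An element $(g,\varsigma)\in O(3)\times\{\pm1\}$ acts on $\CC^3$ by $x+iy\mapsto gx+i\varsigma gy$, and on $T\Sp\times\R$ by $(\omega,p,U)\mapsto(g\omega,\varsigma gp,\varsigma U)$. All our objects will be equivariant under a finite subgroup $\cG$. A function $f$ is called \emph{equivariant} if $f\circ(g,\varsigma)=\varsigma f$ for all $(g,\varsigma)\in\cG$. We use the same word for $2$-forms on oriented surfaces, regarded as densities.

\subsection{Deformations}
Let $\iota\colon N\to X$ be a Lagrangian immersion, where $X$ is $\CC^3$ or $T\Sp$ with the Sasaki metric. By Weinstein's theorem \cite{W}, $\iota$ extends to a symplectic immersion $\Psi$ of a neighborhood of the zero section of $T^*N$, such that the first variation of $\Psi(d\psi)$ at $\psi=0$ is the normal field $J\nabla\psi$.

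We always use the map $\Psi$ given by the normal exponential map and Moser's flow for the fiberwise radial primitive. This construction is local and involves no choices. So it depends smoothly on parameters, and it commutes with constant rescalings of the metric and with isometries that preserve or reverse the symplectic form. On pieces of uniformly bounded geometry, $\Psi$ is defined on a neighborhood of uniform size and has uniformly bounded derivatives.

For a front $\Lambda_0=(\omega_0,p_0,U_0)$, the difference between $\Psi^*(p\cdot d\omega)$ and the tautological form of $T^*\Sigma$ is closed, and it restricts to $dU_0$ on the zero section. Thus it equals $d\hat U$ for an extension $\hat U$ of $U_0$. For $\psi$ small in $C^2$,
\[
\Lambda[\psi]:=\big(\Psi(d\psi),\ \hat U(d\psi)+\psi\big)
\]
is again a front, and it is equivariant if $\Lambda_0$ and $\psi$ are. Its first variation satisfies $\dot U-p_0\cdot\dot\omega=\psi$. In other words, at graphical points $\psi$ is the first variation of $U$ as a function on $\Sp$.

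\subsection{Approximate solutions}
We call an equivariant lift $\Phi$ an \emph{approximate solution} if the following three conditions hold for $s$ sufficiently negative.
\begin{itemize}
\item[(H1)] We have $0<v\le C$ and $\eps\le|s|^{-1/5}$. The manifold $M$ has an atlas of charts of a fixed size, with $s$ as one coordinate and with uniformly smooth transition maps, such that the charts of half the size still cover $M$. In these charts each derivative of $r^{-1}\Phi$ is uniformly bounded, and the least singular value of $r^{-1}d\Phi$ is at least $\eps^C$. The error $\cE$ and each of its derivatives are $O(\eps^k)$ for every $k$.
\item[(H2)] There are a closed surface $\Sigma_\infty$, possibly disconnected, an equivariant branched covering $\Sigma_\infty\to\Sp$ of degree $Q$, and a finite set $F\subset\Sp$ containing the branch values, with the following property. As $\lambda\to0$, the part of $\lambda^{-1}\Phi$ lying over a compact set disjoint from the closed rays through $F$ converges smoothly to the covering given by the cone over $\Sigma_\infty$. No volume concentrates on these rays away from the origin.
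\item[(H3)] One of the following holds.
\begin{itemize}
\item[(a)] The function $v$ is constant.
\item[(b)] We have $v\to0$, $\p_s\log v\to0$ and $v\ge\eps^5$. The equivariant solutions of $d*d\phi+6\phi\,dA=0$ on $\Sigma_\infty$ are the multiples of one function $\phi_0\neq0$. The function $\beta/(r^2\eps v)$ is bounded, and it converges to $\phi_0$ locally uniformly away from $F$.
\end{itemize}
\end{itemize}

\begin{proposition}[Correction]\label{prop:correct}
Let $\Phi$ be an approximate solution and let $l>0$. For some $r_1>0$ there is an equivariant special Lagrangian immersion $\tilde\Phi\colon M\cap\{r<r_1\}\to\CC^3$ such that, in the charts,
\[
r^{-1}(\tilde\Phi-\Phi)=O(\eps^l)\quad\text{in}\quad C^1 .
\]
It defines an integral current without boundary in a cylinder $\{|x|<c\}$, whose tangent cone at the origin is $\R^3$ with multiplicity $Q$.
\end{proposition}

The proof is independent of the two constructions and is given in Section \ref{sec:correct}.

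\subsection{The front of $u_m$}
Fix an odd $m\ge3$ and write $\mu=\bar\mu_m>2$. Let $\vartheta$ be the longitude on $\Sp$. We use the following facts from \cite[Theorem 1 and Section 2.2]{FS}.
\begin{itemize}
\item The function $u_m$ is even across the equator and across the meridians $\vartheta\in\frac\pi m\Z$. Like every solution of the thin obstacle problem, it is locally Lipschitz.
\item On the equator, $u_m$ vanishes on $m$ disjoint closed arcs centered at $\vartheta\in\frac{2\pi}m\Z$ and is positive elsewhere. It is harmonic off the cone over these arcs.
\item In the lune $\{0<\vartheta<\pi/m\}$ with the contact set removed, $\p_\vartheta u_m$ is a positive Dirichlet eigenfunction.
\end{itemize}

Cut two copies of $\Sp$ along the arcs and glue them crosswise. We get a Riemann surface $\Sigma$ of genus $m-1$ and a double covering $\omega_0\colon\Sigma\to\Sp$, branched over the set $F$ of the $2m$ endpoints. Let $U_0=\pm u_m$ on the two copies and $p_0=\nabla_\Sp U_0$. We take $\cG=\{(I,\pm1)\}$, acting by the deck involution, so that equivariant means odd.

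\begin{lemma}\label{lem:FS}
The map $\Lambda_0=(\omega_0,p_0,U_0)$ is a front on $\Sigma$. Apart from the branch points, $U_0$ and $p_0$ vanish together at finitely many points, and these are nondegenerate critical points of $U_0$.
\end{lemma}
\begin{proof}
By odd reflection, $r^\mu U_0$ is harmonic away from the branch rays. So $U_0$ and the Cartesian components of $p_0+\mu U_0\omega_0$ are bounded solutions of equations $d*d\phi+\lambda\phi\,dA=0$ away from the branch points. These equations are elliptic with smooth coefficients on all of $\Sigma$, hence $\Lambda_0$ is smooth.

At a point of $F$ choose a Mercator coordinate $z$ in which the contact set is the negative real axis, and let $w^2=z$. Then
\[
U_0=c\re w^j+O(|w|^{j+1}),\qquad c\ne0,\quad j\ge3\text{ odd}.
\]
The leading term of $\p_\vartheta U_0$ is a multiple of $\re w^{j-2}$. It has a sign in $\{\re w>0\}$, so $j=3$. Thus $p_0$ has invertible differential at $w=0$, and $\Lambda_0$ is a front.

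In the slit lune we have $\p_\vartheta u_m\neq0$. By Hopf's lemma for $\p_\vartheta u_m$, the normal derivative of $u_m$ is strictly monotone along each half of a contact arc. It vanishes at the endpoint, and so nowhere else on the arc. The average of $u_m$ in $\vartheta$ is a zonal eigenfunction on the upper hemisphere which is positive on the equator, so $u_m\neq0$ at the poles.

The remaining common zeros of $U_0$ and $p_0$ lie on the meridians $\vartheta\in\frac\pi m\Z$, off the equator and the poles. There $\p_\vartheta^2u_m\ne0$ by Hopf's lemma. At such a zero the Hessian of $U_0$ is trace-free and nonzero, hence invertible. These zeros are isolated and do not accumulate at the branch points, so there are finitely many.
\end{proof}

\subsection{Construction of the approximate solution}
We take $\eps=r^{\mu-2}$, so $v=\mu-2$, and consider the fronts $\Lambda[\psi(s,\cdot)]$ on $\Sigma$.

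By \eqref{eq:E}, the error is a smooth function of the point of $\Sigma$, of the coefficient $\eps^2$ and of finitely many derivatives of $\psi$. Since graphical points of $\Lambda_0$ are dense, \eqref{eq:Egraph} gives
\begin{equation}\label{eq:lin1}
\cE=\mathcal L\psi+\mathcal N,\qquad \mathcal L\psi:=d*d\psi+(\mu+\p_s)(\mu+1+\p_s)\psi\ dA .
\end{equation}
Here every term in the Taylor series of $\mathcal N$ contains $\eps^2$ or is at least quadratic in $\psi$.

\begin{lemma}\label{lem:formal}
Let $a>0$ and let $E(s)$ be a polynomial in $s$ whose coefficients are smooth odd $2$-forms on $\Sigma$. There is a polynomial $\psi(s)$, whose coefficients are smooth odd functions, such that $\mathcal L(e^{as}\psi)=e^{as}E$.
\end{lemma}
\begin{proof}
The operator $L_a\psi:=d*d\psi+(\mu+a)(\mu+a+1)\psi\,dA$ is elliptic and symmetric, and the equation reads
\[
L_a\psi+\big((2\mu+2a+1)\p_s+\p_s^2\big)\psi\ dA=E .
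\]
Write $E=\phi\,dA+E'$, where $\phi(s)\in\ker L_a$ and $E'(s)$ annihilates $\ker L_a$. For $\phi\,dA$ we use that $(2\mu+2a+1)\p_s+\p_s^2$ is onto on polynomials. For $E'$ we invert $L_a$ on the $L^2(dA)$-orthogonal complement of its kernel, starting from the highest power of $s$.
\end{proof}

Let $q_1,\dots,q_N$ be the critical zeros of Lemma \ref{lem:FS}, one from each pair exchanged by the involution. There are infinitely many odd eigenfunctions in an orthonormal eigenbasis that do not vanish at $q_i$. Otherwise evaluation at $q_i$ would be $L^2$-bounded on smooth odd functions supported away from the branch points. So we can pick $0<a_1<\dots<a_N$ and odd functions $\phi_i\in\ker L_{a_i}$ with $\phi_i(q_i)\ne0$.

Let $\mathcal S\subset(0,\infty)$ be the discrete semigroup generated by $2(\mu-2),a_1,\dots,a_N$. We solve $\cE=0$ in formal series
\begin{equation}\label{eq:series}
\psi\sim\sum_{a\in\mathcal S}e^{as}\psi_a(s),\qquad \psi_a\ \text{ polynomial in }s .
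\end{equation}
The coefficient of $e^{as}$ in $\mathcal N$ involves only the $\psi_{a'}$ with $a'<a$. Hence Lemma \ref{lem:formal} produces the $\psi_a$ inductively. At the step $a=a_i$ we are free to add a multiple of $\phi_i$, which we choose as follows.

Near $q_i$ the function $U(s,\cdot)$ on $\Sp$ has a unique critical point. Its critical value $c_i(s)$ has an expansion of the form \eqref{eq:series}. The coefficient of $e^{a_is}$ in it is $\psi_{a_i}(s,q_i)$ plus terms determined by the previous steps. We choose the multiple of $\phi_i$ so that this coefficient is not zero.

By Borel's lemma there is a smooth odd $\psi$ having the expansion \eqref{eq:series} together with all its derivatives. Let $\Phi$ be the corresponding lift. Then $\cE=O(\eps^k)$ for all $k$, and
\[
(\omega,Y)\to(\omega_0,\ p_0+\mu U_0\omega_0)\qquad\text{smoothly as }s\to-\infty .
\]
The limit is an immersion of $\Sigma$, and $\omega\cdot dx=r\,ds$. So the least singular value of $r^{-1}d\Phi$ is at least $c\eps$. This gives (H1), (H2) with $\Sigma_\infty=\Sigma$, and (H3)(a).

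\subsection{Existence and embeddedness}
The expansion of $c_i$ is not zero, so $|\mu c_i+c_i'|\ge cr^{a_i}$ for small $r$. Near $q_i$ we have
\[
|Y|^2=|\nabla_\Sp U|^2+(\mu U+\p_sU)^2 .
\]
The quantity $|\nabla_\Sp U|$ is comparable to the distance from the critical point. The function $\mu U+\p_sU$ is uniformly Lipschitz and equals $\mu c_i+c_i'$ at that point. Therefore
\begin{equation}\label{eq:Ylow}
|Y|\ge cr^{a_N}\qquad\text{in fixed neighborhoods of }q_1,\dots,q_N .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:correct} with $l\ge2$ so large that $\eps^{l-1}=o(r^{a_N})$ if $N\geq1$. After the rescaling in (c) and a translation in $s$, the maps $\tilde\Phi$ converge in $C^1_{\rm loc}(\R\times\Sigma)$ to the immersion that parametrizes $\{y=\pm\nabla u_m\}\setminus\{0\}$. Together with $|y|\le Cr^{\mu-1}$, this proves (c).

It remains to show that $\tilde\Phi$ is injective for small $r$, since (a) and (b) then follow. Suppose there are pairs of distinct points with the same image and $r\to0$. After rescaling they converge to two points with the same image under the limit immersion. These two points are distinct, by the $C^1$ convergence. So they are $q_i$ and its conjugate, for some $i$.

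Over a conical neighborhood of the ray through $\omega_0(q_i)$, equivariance shows that the image of $\tilde\Phi$ consists of two graphs $y=\pm f(x)$. By \eqref{eq:Ylow} and the choice of $l$, we have $f\ne0$. The two graphs are disjoint, a contradiction.
\end{proof}

\begin{remark}
We used only $\mu>2$ and the conclusions of Lemma \ref{lem:FS}. So the proof applies to every critical $\Z/2\Z$ eigenfunction on $\Sp$, in the sense of \cite{TW,CH}, which has these properties. Without the condition on the critical zeros, it gives a current that is immersed away from the origin.
\end{remark}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}
\subsection{The surfaces $\Sigma_\rho$}
Let $\cG$ be the product of the group of signed permutation matrices with $\{\pm1\}$. It acts on functions by $f\mapsto\varsigma f\circ g^{-1}$. The orbit of the polynomial $A$ in \eqref{eq:A} consists of the eight polynomials $\pm x_1x_2\pm x_2x_3\pm x_3x_1$. The stabilizer $\cK$ of $A$ is generated by the permutations and by $-I$, with $\varsigma=1$. The $\cK$-invariant harmonic quadratic forms are the multiples of $A$.

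With $\nn:=(1,1,1)/\sqrt3$ and the Legendre polynomials $P_j=P_j(\nn\cdot x/r)$, we have
\begin{equation}\label{eq:Afacts}
A=-r^2P_2,\qquad \det D^2A=-2,\qquad \operatorname{cof}D^2A=-2I+3\,\nn\otimes\nn .
\end{equation}

Let $F=\{\pm e_1,\pm e_2,\pm e_3\}$. The group $\cK$ acts transitively on $F$, so we describe each local construction at $e_3$ and copy it to the other five points. We use the stereographic coordinate
\[
z=\sqrt2\ \frac{(x_1-x_2)+i(x_1+x_2)}{1+x_3}.
\]
The stabilizer of $e_3$ in $\cK$ is generated by $z\mapsto-\bar z$. The reflection $R$ in $\{x_1+x_2=0\}$ is $z\mapsto\bar z$. We have
\begin{equation}\label{eq:Asplit}
A=A'+\tfrac12\re z^2+O(|z|^4),\qquad A':=-x_3(x_1+x_2),\qquad A'\circ R=-A' .
\end{equation}

For small $\rho>0$, cut $\Sp$ along $[-\rho,\rho]$ and its five copies. Open each cut into a circle by
\[
z=\tfrac\rho2(\zeta+\zeta^{-1}),\qquad|\zeta|\ge1 .
\]
We obtain a compact surface $S_\rho$ with six boundary circles. Take the eight copies $\cG\times_\cK S_\rho$ and glue them equivariantly, so that $(R,-1)$ fixes the circle $|\zeta|=1$ pointwise. This is consistent, because $(R,-1)\notin\cK$ is an involution that commutes with the stabilizer of $e_3$ in $\cK$.

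The result is a closed Riemann surface $\Sigma_\rho$. The coordinate $\zeta$ extends across the circle, and $(R,-1)$ acts by $\zeta\mapsto1/\bar\zeta$. The projection $\omega_0\colon\Sigma_\rho\to\Sp$ is holomorphic of degree $8$. Equivariant functions on $\Sigma_\rho$ are $\cK$-invariant functions on $S_\rho$, extended by odd reflection.

Let $G$ be a $\cK$-invariant solution of
\[
(\lap_\Sp+6)G=-2\pi\sum_{e\in F}\delta_e .
\]
It exists because every harmonic quadratic form has zero sum over $F$. By symmetry, near $e_3$,
\begin{equation}\label{eq:G}
G=-\log|z|+g_0+g_1\im z+O\big(|z|^2|\log|z||\big),
\end{equation}
with the corresponding bounds for derivatives. We tie the amplitude to the size of the cuts by
\begin{equation}\label{eq:eps}
\eps^2:=\tfrac32\rho^2\big(\log\tfrac2\rho+\tfrac12+g_0\big),\qquad\tau:=\log\eps .
\end{equation}
We use $\tau$ as the parameter. All the derivatives of $\log\rho$ with respect to $\tau$ are bounded.

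The local length scale on $\Sigma_\rho$ is
\[
\ell:=\rho+\dist(\omega_0,F).
\]
Over $\{|z|<5\rho\}$ we use the coordinate $\zeta$. Elsewhere we use conformal disks in $\Sp$ of radius comparable to $\ell$, rescaled to unit size. Letting $\tau$ vary in intervals of a fixed small length, we get charts for $M:=\bigcup_\rho\Sigma_\rho$ with uniformly smooth transition maps. Each $\Sigma_\rho$ is covered by $O(|\log\rho|)$ of them.

We write $f=O^*(w)$ if, in every chart, $f$ and each of its derivatives (including those in $\tau$) are bounded by $C|\log\rho|^Cw$. The constant $C$ may depend on the order of the derivative. For $2$-forms this refers to the coefficient in the chart. For instance $dA=O^*(\ell^2)$ and $\eps=O^*(\rho)$.

\subsection{Construction of $U_0$}
The model for a neck is the planar solution of the thin obstacle problem with contact set $[-\rho,\rho]$,
\[
N:=\re\int_\rho^z\sqrt{z^2-\rho^2}\,dz=\tfrac{\rho^2}8\re(\zeta^2-\zeta^{-2})-\tfrac{\rho^2}2\log|\zeta| .
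\]
It is odd under $\zeta\mapsto1/\bar\zeta$. On $S_\rho\cap\{|z|\ge2\rho\}$ it can be written as
\begin{equation}\label{eq:N}
N=\tfrac12\re z^2-\tfrac{\rho^2}2\big(\log\tfrac{2|z|}\rho+\tfrac12\big)+\rho^2B,\qquad B:=\tfrac12\log|1+\zeta^{-2}|-\tfrac14\re\zeta^{-2}.
\end{equation}
Here $B$ is harmonic and of size $\rho^2/|z|^2$. Let $V$ be the sum of the six copies of $\chi\rho^2B$, where $\chi$ is a fixed radial cutoff equal to $1$ near $z=0$. Set
\[
U_{\rm out}:=A-\tfrac13\eps^2+\tfrac12\rho^2G+V,\qquad U_{\rm in}:=A'+\tfrac12\rho^2g_1\im z+N .
\]
By \eqref{eq:Asplit}, \eqref{eq:G}, \eqref{eq:N} and the choice \eqref{eq:eps},
\begin{equation}\label{eq:match}
U_{\rm out}-U_{\rm in}=O^*(\rho^4)\qquad\text{in}\quad\{2\rho\le|z|\le4\rho\}.
\end{equation}
We define $U_0$ by interpolating from $U_{\rm in}$ to $U_{\rm out}$ in this annulus, with a cutoff depending on $|z|/\rho$. Since $U_{\rm in}$ is odd under $\zeta\mapsto1/\bar\zeta$, the function $U_0$ extends to a smooth equivariant function on $\Sigma_\rho$.

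The identity $2\p_zN=\frac\rho2(\zeta-\zeta^{-1})$ shows that $p_0:=\nabla_\Sp U_0$ is smooth on $\Sigma_\rho$. It also gives $z+2\p_zN=\rho\zeta$, so $\Lambda_0=(\omega_0,p_0,U_0)$ is a front. More precisely, the formulas above show the following.
\begin{equation}\label{eq:bounded}
\parbox{0.82\textwidth}{In each chart, all derivatives of $\Lambda_0$ of positive order are $O(\ell)$, and the differential of $(\omega_0,p_0)$ along $\Sigma_\rho$ has least singular value at least $c\ell$.}
\end{equation}
We also need the smooth equivariant function $Z:=U_0+\p_\tau U_0-p_0\cdot\p_\tau\omega_0$. Its last two terms form the $\tau$-derivative of $U_0$ at a fixed point of $\Sp$. Hence
\begin{equation}\label{eq:Z}
U_0=A+O^*(\rho^2)\quad\text{and}\quad Z=A+O^*(\rho^2)\qquad\text{on}\quad S_\rho .
\end{equation}

\subsection{The equation for $\psi$ and $v$}
The unknowns are an equivariant function $\psi$ on $M$ and the function $v=v(\tau)$. The variable $s$ will be recovered at the end from $d\tau/ds=v$. We denote by $\cE[\psi,v]$ the error \eqref{eq:E} of the fronts $\Lambda[\psi]$, with $\p_s$ replaced by $v\p_\tau$. This expression is polynomial in $v$ and $\p_\tau v$, so it makes sense whatever the sign of $v$. Set
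\[
L\psi:=d*d\psi+6\psi\,dA .
\]

\begin{lemma}\label{lem:taylor}
Let $\psi,v=O^*(\rho^4)$ and $\dot\psi,\dot v=O^*(\rho^k)$, with $k\ge4$. Then
\[
\cE[\psi+\dot\psi,v+\dot v]=\cE[\psi,v]+L\dot\psi+5\dot vZ\,dA+O^*(\rho^{k+2}).
\]
\end{lemma}
\begin{proof}
Fix a chart and freeze $\ell$ at its center. By \eqref{eq:bounded} and the scaling property of $\Psi$, the map $\ell^{-1}(\Lambda[\psi]-\Lambda_0)$ is a uniformly smooth function of the point and of the $1$-jet of $\ell^{-2}\psi$.

Each term of $\cE$ in \eqref{eq:E} contains two differentials along $\Sigma_\rho$ of components of $\omega$ or $Y$, and each of these carries a factor $\ell$. So $\ell^{-2}\cE$ is a smooth function, with bounds independent of the chart, of the point and of the variables
\[
\mathbf q:=\big(\text{a finite jet of }\ell^{-2}\psi,\ \ v,\ \ \p_\tau v,\ \ \eps^2\big)
\]
near $\mathbf q=0$. Here $\eps^2$ is the explicit coefficient in \eqref{eq:E}.

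By \eqref{eq:Egraph} and the density of graphical points, the derivative of $\cE$ at $\mathbf q=0$ in the direction $(\dot\psi,\dot v)$ is $L\dot\psi+5\dot vZ\,dA$. Since $\rho\le\ell\le C$, we have $\mathbf q=O^*(\rho^2)$ and $\dot{\mathbf q}=O^*(\rho^k\ell^{-2})$. The Taylor remainder is $\ell^2\,O^*(\rho^2\cdot\rho^k\ell^{-2})$, as claimed.
\end{proof}

\begin{lemma}\label{lem:link}
Let $E=O^*(\rho^k)$ be an equivariant $2$-form on the fibers of $M$. For small $\rho$ there are an equivariant function $\psi$ and a function $v(\tau)$, both $O^*(\rho^k)$, with
\[
L\psi+5vZ\,dA=E,\qquad\int_{S_\rho}\psi Z\,dA=0 .
\]
\end{lemma}
\begin{proof}
Let $X_\rho$ be the space of $\cK$-invariant functions in $H^1(\Sp)$ that vanish on the cuts. We claim that, for small $\rho$, all $\psi\in X_\rho$ and all $v\in\R$,
\begin{equation}\label{eq:linkest}
\|\psi\|_{H^1}+|v|\le C\,\|L\psi+5vZ\,dA\|_{X_\rho^*}+C\,\Big|\int_{S_\rho}\psi Z\,dA\Big| .
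\end{equation}
Otherwise there is a sequence with $\rho_j\to0$ along which the left side is $1$ and both terms on the right tend to $0$. By \eqref{eq:Z}, a weak limit satisfies $\int\psi A=0$ and $(\lap_\Sp+6)\psi+5vA=0$ in $\Sp\setminus F$. The equation holds on all of $\Sp$, since points have zero capacity. Testing with $A$ gives $v=0$. Then $\psi$ is a multiple of $A$, so $\psi=0$. Thus $\psi_j\to0$ in $L^2$, and testing the equation with $\psi_j$ gives $\psi_j\to0$ in $H^1$. This contradiction proves \eqref{eq:linkest}.

By the Fredholm alternative the problem has a unique solution in $X_\rho\times\R$. The odd extension of $\psi$ is a weak solution on $\Sigma_\rho$, hence smooth.

Every chart is joined to $\p S_\rho$ by a chain of $O(|\log\rho|)$ charts, and the Dirichlet integral is conformally invariant. By Poincar\'e's inequality along the chain, the $L^2$ norm in a chart of any function in $X_\rho$ is at most $C|\log\rho|$ times its $H^1$ norm. Applied to test functions, this gives $\|E\|_{X_\rho^*}\le C|\log\rho|^C\rho^k$. Applied to $\psi$, together with \eqref{eq:linkest} and interior estimates, it gives the required bounds for $v$ and for all derivatives of $\psi$ along $\Sigma_\rho$.

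Finally, lift $\p_\tau$ to an invariant vector field on $M$ with bounded derivatives in the charts. Its flow trivializes $M$, so the solution is smooth in $\tau$. Differentiating the two equations along this field, we find a problem of the same type for the derivatives of $\psi$ and $v$. Its right-hand sides involve only quantities that are already estimated. Induction on the number of $\tau$-derivatives, using \eqref{eq:linkest}, concludes the proof.
\end{proof}

The next computation determines the sign and the size of $v$.

\begin{lemma}\label{lem:first}
The initial error $E_0:=\cE[0,0]$ satisfies $E_0=O^*(\rho^4)$ and
\[
-\int_{S_\rho}A\,E_0=6\pi\eps^2\rho^2+O(\rho^4).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Egraph}, at graphical points,
\[
E_0=LU_0-\eps^2\det D^2(r^2U_0)\,dA .
\]
Consider first the region $|z|\le4\rho$. The last term is $O^*(\rho^4)$, by \eqref{eq:E} and \eqref{eq:bounded}. We have $LA'=0$, while $U_{\rm in}-A'$ is harmonic and $O^*(\rho^2)$. With \eqref{eq:match} this gives $E_0=O^*(\rho^4)$. Since $|A|\le C\ell$, this region contributes $O^*(\rho^5)$ to the integral.

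Outside the six inner regions $U_0=U_{\rm out}$. There $(\lap_\Sp+6)V=O(\rho^4\ell^{-2})$ and $D^2(r^2V)=O(\rho^4\ell^{-4})$. The matrix $D^2(r^2U_0)-D^2A$ is bounded, and it is $O(\eps^2\ell^{-2})$. Using \eqref{eq:Afacts} and $\lap(r^2G)=0$, we get
\[
\det D^2(r^2U_0)=-2+2\eps^2+\tfrac32\rho^2\,\p_\nn^2(r^2G)+O(\eps^4\ell^{-4}).
\]
The terms of order $\eps^2$ in $E_0$ cancel, and
\[
E_0=\Big(-2\eps^4-\tfrac32\eps^2\rho^2\,\p_\nn^2(r^2G)+O\big(\rho^4\ell^{-2}+\eps^6\ell^{-4}\big)\Big)dA .
\]
These bounds hold with derivatives in the charts, so $E_0=O^*(\rho^4)$. We multiply by $A$ and use $\int_\Sp A=0$, $|A|\le C\dist(\cdot,F)$ and $|D^2(r^2G)|\le C\dist(\cdot,F)^{-2}$. The result is
\begin{equation}\label{eq:AE}
-\int_{S_\rho}A\,E_0=\tfrac32\eps^2\rho^2\int_\Sp A\,\p_\nn^2(r^2G)+O(\rho^4).
\end{equation}

To compute the last integral, let $f=r^2G$ and $K=r^{-5}A=-r^{-3}P_2$. The field $(K\p_\nn f-f\p_\nn K)\,\nn$ is homogeneous of degree $-2$, so on $\Sp$ its divergence equals the spherical divergence of its tangential part. The field grows at most logarithmically near $F$, hence this divergence has integral zero. Since $\p_\nn^2K=-12r^{-5}P_4$, we find
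\[
\int_\Sp A\,\p_\nn^2(r^2G)=\int_\Sp G\,\p_\nn^2K=-12\int_\Sp G\,P_4 .
\]
Testing the equation of $G$ with $P_4$, and using $P_4(\pm1/\sqrt3)=-7/18$, gives
\[
-14\int_\Sp G\,P_4=-12\pi\cdot\Big(-\frac7{18}\Big),\qquad\text{that is}\qquad\int_\Sp G\,P_4=-\frac\pi3 .
\]
So the integral on the right of \eqref{eq:AE} equals $4\pi$.
\end{proof}

\subsection{Existence of the solution}
\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $(\psi_1,v_1)$ be given by Lemma \ref{lem:link} with $E=-E_0$. By Lemma \ref{lem:taylor}, $\cE[\psi_1,v_1]=O^*(\rho^6)$. Repeating this step we obtain corrections $\psi_j,v_j=O^*(\rho^{2j+2})$, such that the sum of the first $j$ has error $O^*(\rho^{2j+4})$. Borel summation gives an equivariant $\psi=O^*(\rho^4)$ and $v=v_1+O^*(\rho^6)$ with
\begin{equation}\label{eq:flat}
\cE[\psi,v]=O^*(\rho^k)\qquad\text{for every }k .
\end{equation}

To find $v_1$, multiply the equation for $(\psi_1,v_1)$ by $Z$ and integrate over $S_\rho$. Both $Z$ and $\psi_1$ vanish on $\p S_\rho$, and $LZ=O^*(\rho^2)$ by \eqref{eq:Z}. Therefore
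\[
5v_1\int_\Sp A^2=-\int_{S_\rho}A\,E_0+O^*(\rho^6).
\]
Since $5\int_\Sp A^2=4\pi$, Lemma \ref{lem:first} and \eqref{eq:eps} give
\begin{equation}\label{eq:v}
v=\tfrac32\eps^2\rho^2+O(\rho^4)=(1+o(1))\,\frac{\eps^4}{|\log\eps|}.
\end{equation}
In particular $v>0$ for small $\rho$. We define $s$ by $ds=d\tau/v$. Then $s\to-\infty$ as $\rho\to0$, and $|s|=(\frac14+o(1))|\tau|e^{-4\tau}$. Inverting this relation,
\begin{equation}\label{eq:epsrate}
\eps=\big(\tfrac12+o(1)\big)\Big(\frac{\log|s|}{|s|}\Big)^{1/4}.
\end{equation}

Let $\Phi$ be the lift of $\Lambda[\psi]$. We check that it is an approximate solution.

For (H1) we use the charts above, with $s$ in place of $\tau$ and restricted to intervals of fixed length. The derivatives of $\tau$ with respect to $s$ are bounded, so the upper bounds follow from \eqref{eq:bounded} and \eqref{eq:flat}. Along the fibers,
\[
dY=dp+2(p\cdot d\omega)\,\omega+2U\,d\omega+O(v\ell).
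\]
So by \eqref{eq:bounded} the differential of $(\omega,Y)$ along the fibers has least singular value at least $c\ell$. As $\omega\cdot dx=r\,ds$, the least singular value of $r^{-1}d\Phi$ is at least $c\eps\ell\ge\eps^3$. The bound $\eps\le|s|^{-1/5}$ follows from \eqref{eq:epsrate}.

Condition (H2) holds with $\Sigma_\infty=\cG\times_\cK\Sp$, a union of eight spheres. Indeed the volume of a chart is $O(r^3\ell^2)$. So, in a unit interval of $s$, the region $\{\ell<\delta\}$ has volume $O(r^3\delta^2)$.

Condition (H3)(b) holds with $\phi_0$ the equivariant extension of $A$. Indeed, $v\ge\eps^5$ by \eqref{eq:v}, and $\p_s\log v=\p_\tau v=O^*(\rho^4)$. By \eqref{eq:beta} and \eqref{eq:Z}, on $S_\rho$,
\[
\frac{\beta}{r^2\eps v}=U+\p_\tau U-p\cdot\p_\tau\omega=Z+O^*(\rho^3)=A+O^*(\rho^2).
\]

Proposition \ref{prop:correct}, with $l=2$, now gives the current $T$. On $S_\rho$ we have $Y=\nabla A(\omega)+o(1)$ uniformly, and $\max_\Sp|\nabla A|=2$. Hence $h(r)=(2+o(1))\,r\eps$, and \eqref{eq:rate} follows from \eqref{eq:epsrate}. The origin is singular, because at a regular point $h(r)=O(r^2)$.
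\end{proof}

Away from the axes, the eight sheets of $T$ at scale $r$, with heights divided by $\eps$, converge in $C^1$ to eight distinct linear maps. This gives the lower bound $\mathbf E(r)\ge c\eps^2$ for the tilt excess mentioned in the introduction.

\section{Correction of approximate solutions}\label{sec:correct}
We prove Proposition \ref{prop:correct}. We give $M$ the metric induced by $\Phi$ and denote by $\lap$ its Laplacian. By (H1), the form $\Phi^*\re\Omega$ does not vanish for small $r$, and we use it to orient $M$. Then
\[
\Phi^*\Omega=e^{i\Theta}\dvol,
\]
where $\Theta$ is equivariant and is $O(\eps^k)$ for all $k$, with its derivatives in the charts. The mean curvature vector is $J\nabla\Theta$, see \cite{HL}. By \eqref{eq:beta}, $\nabla\beta$ is the tangential part of $J\Phi$. It follows that
\begin{equation}\label{eq:lapbeta}
\lap\beta=\langle\Phi,\nabla\Theta\rangle=O(\eps^k)\qquad\text{for every }k .
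\end{equation}

We denote by $\|\cdot\|$ the norm of $L^2(r^{-3}\dvol)$. By (H2), the part of $M$ over a unit interval of $s$ has bounded $r^{-3}\dvol$-measure.

For $k>0$ set $\gamma:=2+k\lim_{s\to-\infty}v$. In case (H3)(a) we call $k$ \emph{admissible} if $k\ge12$ and $\gamma(\gamma+1)$ is not an eigenvalue of the Laplacian of $\Sigma_\infty$, for the metric pulled back from $\Sp$. In case (H3)(b) every $k\ge12$ is admissible. In that case $\gamma=2$ is resonant, and we use the almost harmonic function $\beta$ to control the resonant mode.

\begin{lemma}\label{lem:apriori}
For each admissible $k$ there are $r_0>0$ and $C$ such that
\[
\|r^3\eps^k\phi\|\le C\,\|r^5\eps^{k-12}\lap\phi\|
\]
for all equivariant $\phi\in C_c^\infty(M\cap\{r<r_0\})$.
\end{lemma}
\begin{proof}
In case (b) consider the flux
\[
\cW(s):=\int_{\Sigma_s}(\phi\,\p_\nu\beta-\beta\,\p_\nu\phi),\qquad\nu:=\nabla s/|\nabla s| .
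\]
In case (a) set $\cW:=0$.

\textbf{Claim.} For some $r_0$ and $C$,
\begin{equation}\label{eq:claim}
\|r^3\eps^k\phi\|^2\le C\,\|r^5\eps^k\lap\phi\|^2+C\int\eps^{2k}\Big(\frac{\cW}{\eps v}\Big)^2ds .
\end{equation}

We first deduce the lemma. In case (a) there is nothing to do. In case (b) we apply the divergence theorem on $\{r>e^s\}$, using $|\beta|\le Cr^2$ and \eqref{eq:lapbeta}. Since $\eps$ is increasing, the Cauchy--Schwarz inequality gives
\begin{align*}
|\cW(s)|&\le C\int_{\{r>e^s\}}\big(|r^5\lap\phi|+\eps^{13}|r^3\phi|\big)\,r^{-3}\dvol\\
&\le C|s|^{1/2}\eps(s)^{12-k}\big(\|r^5\eps^{k-12}\lap\phi\|+\|r^3\eps^{k+1}\phi\|\big).
\end{align*}
The function $(\eps v)^{-2}|s|\eps^{24}\le|s|\eps^{12}\le|s|^{-7/5}$ is integrable. We insert this in \eqref{eq:claim} and absorb $\|r^3\eps^{k+1}\phi\|$ by taking $r_0$ small.

\emph{Proof of the Claim.} Suppose that $\phi_j$ is supported in $\{r<1/j\}$ and violates \eqref{eq:claim} with $C=j$. Let $m_j$ and $n_j$ be the measures on the $s$-line obtained by pushing forward the integrands on the left and on the right, without the constant. Then $m_j(\R)>j\,n_j(\R)$. There is a point $s_j$ with
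\begin{equation}\label{eq:pick}
\int\frac{d(m_j+jn_j)(s)}{1+(s-s_j)^2}<2\pi\,m_j([s_j,s_j+1]),
\end{equation}
because this inequality holds after integration in $s_j$. Necessarily $s_j\to-\infty$.

We dilate $M$ by $e^{-s_j}$, divide the weight $\eps^k$ by its value at $s_j$, and normalize $\phi_j$ so that $m_j([0,1])=1$. By (H3) the weight $r^3\eps^k$ converges locally uniformly to $r^{1+\gamma}$. By \eqref{eq:pick}, on each region $\{R^{-1}<r<R\}$ the functions $\phi_j$ are bounded in $L^2$ and $\lap\phi_j\to0$ in $L^2$.

Since $|\nabla r|\le1$, Caccioppoli's inequality bounds $\phi_j$ in $H^1$ on these regions. The mean curvature is bounded, so the Michael--Simon inequality \cite{MS} bounds $\phi_j$ in $L^6$. By (H2), no $L^2$ mass concentrates on the rays through $F$.

Hence a subsequence converges to an equivariant function $\phi\not\equiv0$ on the cone over $\Sigma_\infty$. It is harmonic away from the rays, it has finite energy on $\{R^{-1}<r<R\}$, and
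\begin{equation}\label{eq:growth}
\int\frac{(r^{1+\gamma}\phi)^2}{1+s^2}\ r^{-3}\dvol<\infty .
\end{equation}
The rays have zero capacity, so we may test the equation with products of functions of $r$ and eigenfunctions of $\Sigma_\infty$. The coefficient of $\phi$ along an eigenfunction with eigenvalue $\kappa(\kappa+1)$, $\kappa\ge0$, is thus a combination of $r^\kappa$ and $r^{-1-\kappa}$. Only $r^{-1-\gamma}$ is compatible with \eqref{eq:growth}. In case (a) this contradicts admissibility. In case (b) it gives
\[
\phi=c\,r^{-3}\phi_0,\qquad c\ne0 .
\]

In this last case let $\beta_j:=e^{-2s_j}\beta/(\eps v)(s_j)$, and let $\cW_j$ be the flux of $\phi_j$ and $\beta_j$ on the dilated manifold. The function $\eps v$ is slowly varying by (H3), so \eqref{eq:pick} gives $\cW_j\to0$ in $L^2_{\rm loc}(\R)$.

The functions $\beta_j$ are locally bounded, and $\lap\beta_j\to0$ by \eqref{eq:lapbeta}. So they are locally bounded in $H^1$, and they converge to $r^2\phi_0$ in $C^1$ away from the rays. For $\chi\in C_c^\infty(\R)$, the coarea formula gives
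\[
\int\chi\,\cW_j\,ds=\int\chi(s)\,(\phi_j\nabla\beta_j-\beta_j\nabla\phi_j)\cdot\nabla s\ \dvol .
\]
The integrand on the right is bounded in $L^{3/2}$, so small neighborhoods of the rays contribute little. Passing to the limit,
\[
0=5c\int_{\Sigma_\infty}\phi_0^2\,dA\int\chi\,ds ,
\]
which contradicts $c\neq0$. This proves the Claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
Let $k$ be admissible and let $f$ be an equivariant function on $\{r<r_0\}$. By Lemma \ref{lem:apriori}, for equivariant test functions,
\[
\Big|\int f\phi\ \dvol\Big|\le C\,\|\eps^{-k}f\|\,\|r^5\eps^{k-12}\lap\phi\| .
\]
We apply the Riesz theorem in the closure of the space of the functions $r^5\eps^{k-12}\lap\phi$. It gives a linear operator $P$ on equivariant functions with
\begin{equation}\label{eq:P}
\lap Pf=f\quad\text{in }\{r<r_0\},\qquad\|r^{-2}\eps^{12-k}Pf\|\le C\,\|\eps^{-k}f\| .
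\end{equation}
The equation holds against all test functions, by averaging over $\cG$.

Let $[f]_{j,a}$ be the supremum, over the charts contained in $\{r<cr_0\}$, of $\eps^{-a}\|f\|_{C^{j,1/2}}$. Here $c$ is a small constant, and we only consider $f$ supported in $\{r<c^2r_0\}$. Since $\eps^6\le|s|^{-6/5}$ is integrable, $\|\eps^{-k}f\|\le C[f]_{0,k+3}$.

By (H1), $\Phi$ has uniformly bounded geometry at the scale $r\eps^{C}$, for a suitable $C$. So the Schauder estimates, and the bounds for the Weinstein map $\Psi$ of $\Phi$, lose only fixed powers of $\eps$. In what follows $k_1$ is a large number that accounts for these losses, and it \emph{does not depend on $k$}. From \eqref{eq:P} we get
\begin{equation}\label{eq:schauder}
[r^{-2}Pf]_{2,\,k-k_1}\le C\,[f]_{0,\,k+3}.
\end{equation}

The immersion $\Psi(d\varphi)$ is defined when $[r^{-2}\varphi]_{2,k_1}\le1$ and $r$ is small. The first variation of the Lagrangian angle along $J\nabla\varphi$ is $\lap\varphi$. Hence the angle of $\Psi(d\varphi)$ is
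\[
\Theta+\lap\varphi+\mathcal Q(\varphi),
\]
where $\mathcal Q(0)=0$ and, in each chart,
\begin{multline}\label{eq:Q}
\|\mathcal Q(\varphi)-\mathcal Q(\varphi')\|_{C^{0,1/2}}\\
\le C\eps^{-k_1}\big(\|r^{-2}\varphi\|_{C^{2,1/2}}+\|r^{-2}\varphi'\|_{C^{2,1/2}}\big)\,\|r^{-2}(\varphi-\varphi')\|_{C^{2,1/2}} .
\end{multline}

Fix an admissible $k\ge3k_1+l+4$. Let $\chi$ be a cutoff depending on $r/r_1$, equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$. Consider the map
\[
f\mapsto-\chi\,\big(\Theta+\mathcal Q(Pf)\big)
\]
on equivariant functions supported in $\{r\le2r_1\}$ with $[f]_{0,k+3}\le1$. We have $2k-3k_1\ge k+4$. So, by \eqref{eq:schauder} and \eqref{eq:Q}, its Lipschitz constant is at most $C\sup_{r\le2r_1}\eps$. Moreover $[\chi\Theta]_{0,k+3}\to0$ as $r_1\to0$. For small $r_1$ the map is a contraction of this set, and it has a fixed point $f$.

The immersion $\tilde\Phi:=\Psi(dPf)$ is equivariant and has angle zero in $\{r<r_1\}$. It is smooth by elliptic regularity. By \eqref{eq:schauder} and the bounds on $\Psi$, it satisfies the stated $C^1$ estimate, and its induced metric is $1+o(1)$ times that of $\Phi$.

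Let $T$ be the current defined by $\tilde\Phi$ in the cylinder $\{|x|<r_1/2\}$. It is calibrated by $\re\Omega$ and has no boundary away from the origin. By (H2) its mass in $\{|x|<\lambda\}$ is $O(\lambda^3)$. Cutting off test forms at scale $\lambda$ and letting $\lambda\to0$, we see that $T$ has no boundary at the origin either. Finally, (H2) shows that the dilations of $T$ converge to $\R^3$ with multiplicity $Q$.
\end{proof}

\end{document}
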